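\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{con}[thm]{Control}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\corr}{corr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\ep}{\varepsilon}
\newcommand{\Q}{\mathcal Q}
\newcommand{\m}{\mathfrak m}
\newcommand{\dd}{\mathfrak d}
\newcommand{\tc}{\mathsf c}

\title[Scaling limit in a long-range random environment]{The Scaling Limit and Exit Laws of Isotropic Diffusions in a Long-Range Random Environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

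\begin{document}

\begin{abstract}
We consider Brownian motion in $\R^d$, $d\geq3$, with a small, bounded, isotropic random drift which is neither a gradient nor divergence free, and whose correlations decay like $\abs{x}^{-2+2\ep}$. For small $\ep>0$ we prove that the quenched law has a scaling limit. Time scales like the $z$-th power of length, with $z=2-(1-\kappa)\ep+O(\ep^{3/2})$, where $\kappa$ is the ratio of gradient to solenoidal energy. The limit is a self-similar diffusion in which the disorder survives. It is a function of the underlying Gaussian field, and does not depend on the microscopic form or strength of the drift. The exit laws from large domains converge to the random exit laws of this diffusion.
\end{abstract}

\maketitle

\section{Introduction}

This paper identifies the large-scale behavior of the diffusion on $\R^d$, $d\geq3$, with generator
\begin{equation}\label{gen}
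\mathcal L=\tfrac12\Delta+b(x,\xi)\cdot D,
\end{equation}
when the drift is small, bounded, stationary and isotropic, and its correlations decay slightly more slowly than $\abs x^{-2}$. For a finite range of dependence the limit is Brownian motion, by Sznitman and Zeitouni \cite{SZ}, and the exit laws converge to harmonic measure, by Fehrman \cite{F}. Here the limit is a different process, which has to be constructed.

The environment is built from a Gaussian field. Fix $\kappa>0$ and put $\alpha=1-\ep$. Let $\xi$ be the centered Gaussian $\R^d$-valued random distribution with covariance $\int e^{ik\cdot(x-y)}\hat C(k)\,dk$, where
\begin{equation}\label{spec}
\hat C(k)=\frac{d}{4\abs{S^{d-1}}}\abs k^{2\alpha-d}\Big(\frac1{d-1}\Big(I-\frac{k\otimes k}{\abs k^2}\Big)+\kappa\frac{k\otimes k}{\abs k^2}\Big).
\end{equation}
Its covariance is homogeneous of degree $-2\alpha$, and $\xi^R=R^\alpha\xi(R\,\cdot)$ has the law of $\xi$. Fix a smooth radial probability density $\zeta$ supported in $B_{1/2}$, and write $\xi_\ell=\ell^{-d}\zeta(\cdot/\ell)*\xi$. If $Y$ is a square integrable function of the field in a bounded set, its projection on the first Wiener chaos has the form $\xi(h)$. We call $\m(Y)=\int h$ the \emph{mass} of $Y$. It is the mean response of $Y$ to the addition of a constant to $\xi$.

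Fix $\m_0>0$. The drift is $b(x,\xi)=\gamma\Phi(\xi(x+\cdot))$, where
\begin{equation}\label{steady}
\begin{gathered}
\Phi\text{ depends only on the field in }B_1\text{ and commutes with orthogonal transformations,}\\
\abs\Phi\leq1,\qquad b(\cdot,\xi)\text{ is Lipschitz},\qquad \m(\Phi)\geq\m_0,\qquad \ep\leq\gamma\leq\ep^{1/4}.
\end{gathered}
\end{equation}
By isotropy $\m(\Phi)$ is a multiple of the identity, which we regard as a number. For small $\m_0$, an example is $b=\gamma\,\zeta*(\xi_1/\sqrt{1+\abs{\xi_1}^2})$. It meets all the standing assumptions of \cite{F,SZ} except the finite range of dependence. We write $P_{x,\xi}$ for the law of the diffusion (\ref{gen}) started at $x$, and $\dist$ for the Prokhorov distance between laws on $C([0,\infty);\R^d)$.

\begin{thm}\label{main}
Fix $d\geq3$, $\kappa>0$ and a small $\m_0>0$. For every sufficiently small $\ep>0$ there are an exponent
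$$z=2-(1-\kappa)\ep+O(\ep^{3/2})$$
and laws $(\mathbf P^\xi_x)_{x\in\R^d}$ on continuous paths, measurable in $\xi$, with the following properties.
\begin{enumerate}
\item[(i)] Almost surely they form a strong Markov family which is continuous in $x$. The family is covariant under Euclidean motions. For each $R>0$, almost surely the law of $R^{-1}X_{R^zt}$ under $\mathbf P^\xi_{Rx}$ is $\mathbf P^{\xi^R}_x$.
\item[(ii)] For every $(\Phi,\gamma)$ satisfying (\ref{steady}) there is $\tc>0$ such that, for every compact $\mathcal C\subset\R^d$,
$$\sup_{x\in\mathcal C}\dist\Big(\text{law of }(R^{-1}X_{\tc R^zt})_{t\geq0}\text{ under }P_{Rx,\xi},\ \mathbf P_x^{\xi^R}\Big)\longrightarrow0\quad\text{in probability as }R\to\infty.$$
\end{enumerate}
\end{thm}

Thus the rescaled quenched law converges in distribution, jointly with the field. The microscopic data $(\Phi,\gamma)$ affect only the constant $\tc$. The limit is superdiffusive if $\kappa<1$ and subdiffusive if $\kappa>1$.

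Now let $U$ be a bounded domain with a uniform exterior ball condition, and let $g\in C(\partial U)$. The exit law from $RU$ is described by the solution of
\begin{equation}\label{dir}
\tfrac12\Delta u^R+R\,b(Rx,\xi)\cdot Du^R=0\ \text{ in }U,\qquad u^R=g\ \text{ on }\partial U.
\end{equation}
Put $\mathbf u^\xi(x)=\mathbf E_x^\xi g(X_{\tau_U})$, where $\tau_U$ is the exit time from $U$.

\begin{thm}\label{exit}
Under the assumptions of Theorem \ref{main}, $\norm{u^R-\mathbf u^{\xi^R}}_{L^\infty(\overline U)}\to0$ in probability. Hence $u^R$ converges in law in $C(\overline U)$ to $\mathbf u^\xi$, which does not depend on $(\Phi,\gamma)$. The exit law of $\mathbf P_0^\xi$ from $B_1$ is not deterministic. In particular, it is not harmonic measure.
\end{thm}

The proof is a renormalization of the resolvent. At each scale the resolvent is close to that of $\frac12\Delta+\lambda\xi_\ell\cdot D$, and the effective strength $\lambda$ obeys
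$$\frac{d\lambda}{d\log L}\approx(\ep-\lambda^2)\lambda.$$
This is proved in Section \ref{pert} for kernels without defects. Since $\lambda$ settles near $\sqrt\ep$, the disorder does not decay, and traps cannot be expected to become rarer at large scales. Sections \ref{ind} and \ref{time} control them. This leaves an error which is small but does not tend to zero, so it does not yet give a limit.

The limit comes from Section \ref{comp}. Two environments are built from the same field, and we measure how well the solutions for one approximate the solutions for the other. This error is shown to decay geometrically from scale to scale. For this, every error term, including those caused by traps, has to be proportional to the error at the previous scale. Two devices make this possible. The error is tested only on local solutions and then extended by the Hahn--Banach theorem, which keeps it exactly local. And Proposition \ref{cascade} propagates moment bounds through arbitrarily many scales with no loss of integrability.

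Weak isotropic disorder with short-range correlations was treated by Bricmont and Kupiainen \cite{BK} on the lattice and in \cite{SZ} in the continuum. Its exit laws were studied by Bolthausen and Zeitouni \cite{BZ}, by Baur and Bolthausen \cite{BB}, and in \cite{F}. For long-range correlations, a nontrivial fixed point with exponents depending on $\kappa$ was predicted by Bouchaud, Comtet, Georges and Le Doussal \cite{BCGL} and by Honkonen and Karjalainen \cite{HK}; see also \cite{BG}. The closest rigorous results are due to Armstrong, Bou-Rabee and Kuusi. For incompressible drifts they prove a superdiffusive central limit theorem at $\ep=0$ \cite{ABK1}. For small $\ep>0$ they obtain the exponent $z=2-\ep$, together with an approximation by the Laplacian whose error does not decay with the scale \cite{ABK2}. For the gradient of a weak log-correlated potential they construct a unique scaling limit \cite{ABK3}. In these works the operator has divergence form and an explicit invariant measure. Neither is available for (\ref{gen}). We know of no earlier construction of a scaling limit for the drifts considered here.

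Several ideas are borrowed. The renormalization of transition kernels comes from \cite{BK}, the use of H\"older operator norms from \cite{SZ}, and the replacement of the kernel on bad regions from \cite{BZ}. Comparing operators through their solutions is in the spirit of Avellaneda and Lin \cite{AL}, and the use of an inflated domain at the boundary follows \cite{F}. The result is perturbative in $\ep$, and the endpoints $\kappa=0$ and $\kappa=\infty$ are not covered.

Section \ref{prelim} contains the notation and the facts needed about $\xi$. Sections \ref{pert}--\ref{time} treat one environment, and Section \ref{comp} compares two. The theorems are proved in Section \ref{end}.

\section{Preliminaries}\label{prelim}

\subsection{Notation}

The open ball of radius $s$ about $x$ is $B_s(x)$, and $B_s=B_s(0)$. The symbols $\P$, $\E$ and $\norm\cdot_p$ refer to the field, and $P_x$, $E_x$ to the path. Until Section \ref{end}, constants $C,c$ depend only on $d,\kappa,\m_0$, and $\ep$ is small in terms of these. Suprema over uncountable families are universally measurable, and we do not mention this again. The parameters are
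\begin{equation}\label{par}
\eta=\ep^{1/5},\quad\delta=\eta^{44},\quad r_1=(\log\tfrac1\ep)^2,\quad r=r_1^3,\quad M\in[\ep^{-\theta},\ep^{-2\theta}],\quad\Lambda=M^K.
\end{equation}
The exponents in expressions $M^C$ will depend only on $d$. The constant $\theta>0$ is fixed so small that all of them satisfy $M^C\leq\ep^{-1/100}$, and $K\geq1000/\theta$ is a fixed integer. All estimates are uniform in $M$. As $M$ varies, $\Lambda$ covers an interval $[\Lambda_0,\Lambda_0^2]$.

We use a version of the notation of \cite{EKY}. Write $Y\prec e$, or $Y=O_\prec(e)$, if for every $p<\infty$ and $\vartheta>0$ one has $\norm Y_p\leq\ep^{-\vartheta}e$ for small $\ep$, uniformly in all other data. A quantity is \emph{negligible} if it is $\prec\ep^p$ for every $p$. An event is \emph{overwhelming} if its complement has negligible probability. The relation $\prec$ survives products, a bounded number of iterations, and maxima over $\ep^{-C}$ terms. Note that $r^C\prec1$ and $\Lambda^\ep\to1$.

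\subsection{The Gaussian Field}

For an open set $U$, let $\mathcal F(U)$ be generated by the variables $\xi(h)$ with $h\in C_c^\infty(U)$. Let $\corr(U,V)$ be the supremum of the correlations between such variables for $U$ and for $V$. Write $\norm h=\norm{\xi(h)}_2$.

\begin{prop}\label{cor}
If $h$ is supported in $B_s$ and $g$ is smooth, then
\begin{equation}\label{dual}
\abs{\langle h,g\rangle}\leq Cs^\alpha\norm h\max_{j\leq d}s^j\sup_{B_{2s}}\abs{D^jg}.
\end{equation}
Moreover $\corr(B_s,V)\leq C(s/d(0,V))^\alpha$. If $\abs{x-y}\geq4(s+s')$, then $\corr(B_s(x),B_{s'}(y))\leq C(ss')^\alpha\abs{x-y}^{-2\alpha}$.
\end{prop}

\begin{proof}
Since $0<\kappa<\infty$, the norm $\norm h$ is equivalent to that of $\dot H^{\alpha-d/2}$. A bump of height one and width $s$ has dual norm of order $s^\alpha$. This gives (\ref{dual}).

The covariance kernel is smooth away from the origin and homogeneous of degree $-2\alpha$. By (\ref{dual}), its convolution $g$ with $h$ satisfies $\abs{D^jg(x)}\leq Cs^\alpha\norm h\abs x^{-2\alpha-j}$ for $\abs x\geq3s$. The part of $g$ on a dyadic annulus of radius $R$ therefore has dual norm at most $C\norm h(s/R)^\alpha$. Summing over $R\geq d(0,V)/2$ gives the first correlation bound. A second use of (\ref{dual}) gives the other.
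\end{proof}

In particular, $\abs{\m(Y)}\leq Cs^\alpha\norm Y_2$ if $Y$ is $\mathcal F(B_s)$-measurable. The substitute for independence is the following form of the Brascamp--Lieb inequality. It is \cite[Theorem 1(i)]{CDP} for finitely many Gaussian variables, and follows in general by martingale convergence.

\begin{thm}\label{BL}
Let $Y_i\geq0$ be finitely many variables, with $Y_i$ measurable for $\mathcal F(U_i)$. If the matrix $(\corr(U_i,U_j))$ has operator norm at most $p$, then $\E\prod Y_i\leq\prod\norm{Y_i}_p$.
\end{thm}

The next estimate says that the large-scale averages of a local field are governed by its mean and its mass.

\begin{prop}\label{avg}
Let $Y$ be $\mathcal F(B_s)$-measurable, $s\geq1$, and let $Y(x)$ be its translates. For $g\in C_c^\infty(B_1)$, $R\geq1$ and even $p$,
$$\Big\lVert\int R^{-d}g(x/R)\big(Y(x)-\E Y-\m(Y)\cdot\xi_1(x)\big)dx\Big\rVert_p\leq C_ps^CR^{-5/4}\norm g_{C^{d+1}}\norm Y_{2p}.$$
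\end{prop}

\begin{proof}
We may assume $R\geq Cs^{12}$. We use two standard facts from \cite{J}. All $L^p$ norms are equivalent on a fixed chaos. And conditioning on $\mathcal F(V)$ has norm at most $\corr(U,V)^j$ on the $j$-th chaos of $\mathcal F(U)$.

The first chaos of the integrand is $\xi(h)$ with $\int h=0$. By (\ref{dual}), the averaged $h$ is a function supported in $B_{2R}$ and bounded by $Cs^2R^{-d-1}$ times the norms on the right. It contributes $Cs^2R^{-1-\alpha}$. A chaos of order $2\leq j\leq j_0$ has correlation at most $\min(1,C(s/\abs x)^{4\alpha})$. It contributes $Cs^CR^{-5/4}$, since $\min(d,4\alpha)>5/2$.

Let $Y'$ be the part of $Y$ of order above $j_0$, and expand the $p$-th power of its average. Suppose that one of the $p$ points is at distance at least $R^{1/6}$ from the others. Conditioning on the field far from that point bounds the term by $C_p(Cs/R^{1/6})^{\alpha j_0}\norm Y_{2p}^p$. This is small enough if $j_0=j_0(p)$ is large. The remaining configurations have relative volume at most $C_pR^{-5dp/12}\leq C_pR^{-5p/4}$.
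\end{proof}

\subsection{Random Kernels}

A \emph{random kernel} is a family of finite signed measures $S(x,dy)$ of constant total mass, depending on $\xi$ and covariant under Euclidean motions. It is \emph{local with radius $s$} if $S(x,\cdot)$ is supported in $B_s(x)$ and is $\mathcal F(B_s(x))$-measurable. It is \emph{local} if this holds with $s=r^C$. It is \emph{admissible} if there is a local kernel $S^\circ$ of the same total mass such that $\sup_{x\in B_1}\int(1+\abs y^2)\abs{S-S^\circ}(x,dy)$ is negligible. Put
$$\abs\varphi_\delta=\sup\abs\varphi+\sup_{x,y}\frac{\abs{\varphi(x)-\varphi(y)}}{(\abs{x-y}\vee\delta)^{1/2}}.$$
Let $\norm S_x$ be the supremum of this norm of $S\varphi$, computed on $B_2(x)$, over $\abs\varphi_\delta\leq1$. Let $\norm S^*_x$ be the same supremum over $\sup\abs\varphi\leq1$. The subscript is omitted when $x=0$.

To \emph{rescale} is to pass to a unit of length $M$ times larger. The field is then replaced by $\xi^M$, and $\delta$ by $\delta/M$. This costs at most a factor $M^{1/2}$ in the norms, in the sense of $\prec$.

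Both norms are comparable with total variation up to a power of $\ep$. Hence negligible errors in total variation are negligible in norm. A bound $\norm S\prec e$ holds simultaneously on any ball of radius $\ep^{-C}$. Hence products of admissible kernels with such bounds are admissible, and the bounds multiply.

For admissible $S$ with $S1=0$, define
$$v(x)=\int(y-x)S^\circ(x,dy),\qquad w(x)=\int(y-x)\otimes(y-x)S^\circ(x,dy).$$
By isotropy $\E v=0$, while $\E w=\dd(S)I$ and $\m(v(0))=\m(S)I$ for two numbers $\dd(S)$ and $\m(S)$. If $\norm S\prec e$, then $v$, $w$, $\dd(S)$ and $\m(S)$ are all $\prec e$. The choice of $S^\circ$ changes them negligibly.

\section{The Perturbative Renormalization}\label{pert}

For a Markov kernel $P$ and a real number $N>1$, put
$$q=1-\frac1N,\qquad G[P]=\frac1N\sum_{i\geq0}q^iP^i,\qquad P_N=PG[P].$$
Thus $P_N$ is the law of the chain after a geometric number of steps with mean $N$. If $P=(1-\mathcal L)^{-1}$, then $P_N=(1-N\mathcal L)^{-1}$. One has $(P_N)_{N'}=P_{NN'}$, the operators $G$ compose accordingly, and
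\begin{equation}\label{alg}
G[P]=N^{-1}+qP_N,\qquad N(P-1)G[P]=P_N-1,\qquad P_N-\tilde P_N=NG[P](P-\tilde P)G[\tilde P].
\end{equation}

Let $H_t=(1-\frac t2\Delta)^{-1}$, $H=H_1$ and $\Theta_0=H(H-1)=H\frac12\Delta H$. The reference kernels are the Taylor polynomials in $\lambda$ of $(1-t(\frac12\Delta+\lambda\xi_\ell\cdot D))^{-1}$, namely
$$\Q(\lambda,\ell,t)=\sum_{j=0}^{20}\lambda^jQ_j(\ell,t),\qquad Q_j(\ell,t)=H_t(t\,\xi_\ell\cdot DH_t)^j.$$
We always have $\ep^C\leq\ell\leq1$ and $\frac12\leq t\leq2$. The argument $t$ is omitted when it equals one, and $\dot\Q=\partial_\lambda\Q$. The kernels of $H_t$ and $DH_t$ are integrable and decay exponentially, so $Q_j$ is admissible. Its local version is obtained by cutting the field and the measure to $B_r(x)$, and restoring the total mass with an atom at $x$.

\begin{prop}\label{lin}
Let $S$ be admissible with $S1=0$ and $\norm S\prec e$. Let $N=M^2$, and let $S'$ be $NG[H]SG[H]$, rescaled. Then, for any $\ell\leq1/M$,
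\begin{equation}\label{lin1}
\norm{S'-\dd(S)\Theta_0-\m(S)M^\ep Q_1(\ell)}\prec M^{-1/4}e.
\end{equation}
If $\norm S^*\prec e$, then $\norm{S'}^*\prec e$. Also $\norm{Q_1(\ell)}^*\prec1$.
\end{prop}

\begin{proof}
We may take $S$ local. We work in the new units and in H\"older--Besov spaces $C^s$ with weight $(1+\abs x)^{-1}$. The operator $H$ gains two derivatives. Multiplication is bounded from $C^{-s}\times C^{s'}$ to $C^{-s}$ if $s'>s>0$ and the second factor is unweighted; see \cite[Chapter 2]{BCD}. Proposition \ref{avg} and the moment criterion for these spaces \cite{FM} give, for small $\vartheta>0$,
\begin{equation}\label{bes}
\begin{gathered}
\norm{Mv(M\cdot)-\m(S)M^\ep\xi_\ell}_{C^{-5/4}}+\norm{w(M\cdot)-\dd(S)I}_{C^{-1/4}}\prec M^{-1/4}e,\\
\norm{Mv(M\cdot)}_{C^{-1+2\vartheta}}\prec M^{2\vartheta}e,\qquad\norm{\xi_\ell}_{C^{-1+2\vartheta}}\prec\ell^{-2\vartheta}.
\end{gathered}
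\end{equation}
Below the scale $1/M$ we used the pointwise bounds on $v$ and $w$. The arbitrarily small loss of regularity in the criterion is absorbed by $\prec$.

By (\ref{alg}), $S'=G[H]S+qSH+q^2H(NS)H$. If $\abs\varphi_{\delta/M}\leq1$, then $\varphi$ oscillates by at most $r^CM^{-1/2}$ over the range of $S$. So the first term has norm $\prec M^{-1/2}e$. Its starred norm is $\prec e$ if $\norm S^*\prec e$.

If $\varphi$ is bounded, then $\psi=H\varphi$ is Lipschitz, so the second term has starred norm $\prec M^{-1/2}e$. Moreover $\psi\in C^{2-\vartheta}$, and so $NS\psi=Mv(M\cdot)\cdot D\psi+O_\prec(M^\vartheta e)$. Since $\vartheta$ is arbitrary, the second line of (\ref{bes}) gives $\norm{H(NS)H}^*\prec e$ and $\norm{Q_1}^*\prec1$. This proves the starred bounds.

These bounds allow us, in the third term, to replace $\varphi$ by its mollification at scale $1/M$. The mollification differs from $\varphi$ by $CM^{-1/2}$ and is bounded in $C^{1/2}$. Then $\psi\in C^{5/2}$, and
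$$NS\psi=Mv(M\cdot)\cdot D\psi+\tfrac12\tr(w(M\cdot)D^2\psi)+O_\prec(M^{-1/2}e).$$
Apply $H$ and use the first line of (\ref{bes}) to obtain (\ref{lin1}).
\end{proof}

\begin{prop}\label{bare}
For $j\leq20$ one has $\norm{Q_j(\ell,t)}^*\prec1$. There are numbers $\mathsf a_\ell,\mathsf b_\ell\prec1$ such that, for $\abs\lambda\leq1$,
\begin{equation}\label{marg}
\begin{aligned}
\dd(\Q-H)&=t-1+\lambda^2\mathsf a_\ell+O_\prec(\lambda^4+\lambda^2\abs{t-1}),\\
\m(\Q-H)&=t\lambda+\lambda^3\mathsf b_\ell+O_\prec(\abs\lambda^5+\abs\lambda^3\abs{t-1}).
\end{aligned}
\end{equation}
These expansions may be differentiated in $\lambda$. Furthermore,
\begin{equation}\label{loop}
\mathsf a_{\Lambda^{-2}}-\mathsf a_{\Lambda^{-1}}=(1-\kappa)\log\Lambda+O_\prec(\ep),\qquad\mathsf b_{\Lambda^{-2}}-\mathsf b_{\Lambda^{-1}}=-\kappa\log\Lambda+O_\prec(\ep).
\end{equation}
\end{prop}

\begin{proof}
A dilation reduces the first claim to $t=1$. We may also decrease $\delta$ so that $\delta\leq\ell$. Proposition \ref{lin} holds with $M$ replaced by $M'=\ep^{-\vartheta}$, for any $\vartheta>0$. If $\ell\geq1/M'$, then directly $\norm{Q_j}^*\prec M'^j$.

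Let $Q_j'$ be the coefficients of the resolvent at time $N=M'^2$. After rescaling they equal $M'^{j\ep}Q_j(\ell/M')$. By (\ref{alg}),
$$Q_j'=NG[H]Q_jG[H]+qNG[H]\sum_{0<i<j}Q_iQ_{j-i}'.$$
Every $\ell\geq\ep^C$ is reached in a bounded number of such steps, and the first term costs no power of $M'$. Induction on $j$ gives $\norm{Q_j}^*\prec M'^{C_j}$, with $C_j$ independent of $\vartheta$. This proves the first claim.

By parity in $\xi$, $\dd(Q_j)=0$ for odd $j$ and $\m(Q_j)=0$ for even $j$. Up to negligible errors, $\dd(H_t-H)=t-1$ and $\m(Q_1)=t$. Put $\mathsf a_\ell=\dd(Q_2(\ell))$ and $\mathsf b_\ell=\m(Q_3(\ell))$.

To compute these numbers, add a constant drift $F$, so that $H$ has symbol $h(k)=(1+\frac12\abs k^2-iF\cdot k)^{-1}$. With $\hat C_\ell=\hat\zeta(\ell k)^2\hat C$,
$$\E\,Q_2e^{ip\cdot x}\big|_{x=0}=-h(p)^2\int p\cdot\hat C_\ell(k)(p+k)\,h(p+k)\,dk.$$
The term quadratic in $p$ at $F=0$ is $-\frac12\mathsf a_\ell\abs p^2$. The term bilinear in $p$ and $F$ is $i\mathsf b_\ell\,p\cdot F$. Thus, with $h$ taken at $F=0$,
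$$\mathsf a_\ell=\frac2d\int\big(h\tr\hat C_\ell-h^2\,k\cdot\hat C_\ell k\big)dk,\qquad\mathsf b_\ell=-\frac1d\int h^2\,k\cdot\hat C_\ell k\,dk.$$
For general $t$, one replaces $h$ by $(t^{-1}+\frac12\abs k^2)^{-1}$ and multiplies by $t$. This changes the integrals by $O_\prec(\abs{t-1})$, and (\ref{marg}) follows.

In the difference between the two cutoffs, the factor $\hat\zeta(k/\Lambda^2)^2-\hat\zeta(k/\Lambda)^2$ is $O(\abs k^2/\Lambda^2)$. So $h$ may be replaced by $2/\abs k^2$ at cost $O(\Lambda^{-1})$. By (\ref{spec}), the two differences are then $1-\kappa$ and $-\kappa$ times
$$\int_0^\infty\big(\hat\zeta(k/\Lambda^2)^2-\hat\zeta(k/\Lambda)^2\big)k^{-1-2\ep}dk=\log\Lambda+O_\prec(\ep).\qedhere$$
\end{proof}

For a local Markov kernel $P$, run the chain until the geometric time with mean $N$, or until it has moved more than $r_1M$ if this happens first. Let $\mathcal R_NP$ be the resulting kernel, rescaled. It is local with radius $2r_1$.

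\begin{prop}\label{small}
Let $P,\tilde P$ be local Markov kernels at distance $\prec\eta$ from $H$. Let their time ratios $N,\tilde N$ be $M^2(1+O_\prec(\eta))$. For admissible $Z$ with $Z1=0$, let $\mathcal TZ$ be $NG[P]ZG[\tilde P]$, rescaled.
\begin{enumerate}
\item[(i)] On an overwhelming event, the chain moves $r_1M$ before the geometric time with probability at most $C\exp(-cr_1)$, and $\norm{\mathcal R_NP}^*\leq C+CM^{-3/2}\sup_{\abs x\leq2M^2}\norm P_x^*$. In particular $\mathcal R_NP$ is a local version of $P_N$, and $\mathcal TZ$ is admissible.
\item[(ii)] If $\norm Z\prec e$, then $\mathcal TZ=\dd(Z)\Theta_0+\m(Z)M^\ep Q_1(\ell)+O_\prec(M^{-1/4}e)$ for any $\ell\leq1/M$.
\item[(iii)] Let $\Q=\Q(\lambda,\ell,t)$ with $\abs\lambda,\abs{t-1}\prec\eta$, and let $\Q'=\Q(\lambda M^\ep,\ell/M,tN/M^2)$. If $\norm{P-\Q}\prec e$, then $\mathcal R_NP-\Q'$ has the expansion in (ii) with $Z=P-\Q$, up to a further error $O_\prec(M^C\eta^{21})$. If also $\norm{\tilde P-\Q}\prec e$ and $\abs{\tilde N/N-1}\prec e$, then up to errors $O_\prec(M^C(e+\eta^{20}))$,
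$$\mathcal T\dot\Q=M^\ep\dot\Q',\qquad\mathcal T(\Q(\Q-1))=\Q'(\Q'-1).$$
\end{enumerate}
\end{prop}

\begin{proof}
On an overwhelming event, $S=P-H$ has norm at most $\eta^{3/4}$ throughout $B_{3M^2}$. The steps of $P$ there have mean $o(1/M)$, bounded second moment, and length at most $r^C$. For small $c$ and a unit vector $\nu$, the function $\psi(y)=\exp(c\,y\cdot\nu/M)$ therefore satisfies $qP\psi\leq\psi$. This gives the tail bound.

We may thus multiply $S$ by a Lipschitz cutoff of $B_{M^2}$ at negligible cost. The kernel $H$ is a contraction for $\abs\cdot_\delta$, and $N\norm S$ is small. A Neumann series gives $G[P]-G[H]=O_\prec(M^C\eta)$, and the same bound holds for the change from $N$ to $M^2$. Now (ii) follows from Proposition \ref{lin}.

By (\ref{alg}), $P_N=H_N+G[H]S+qNG[H]SP_N$. In the starred norm, the last term can be absorbed by the left side. The middle term is $N^{-1}S+qH_NS$, and $S$ has total variation at most two. This proves (i).

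The exact resolvents satisfy $(1-qP)P_N=P/N$. Truncating this identity in $\lambda$ gives, before rescaling, $(1-q\Q)\Q'=\Q/N+\mathcal E$. Here $\mathcal E\prec M^C\eta^{21}$ and $\partial_\lambda\mathcal E\prec M^C\eta^{20}$. Hence
$$P_N-\Q'=NG[P]\big((P-\Q)(N^{-1}+q\Q')-\mathcal E\big),$$
and the first part of (iii) follows as (ii) did. Differentiating the truncated identity gives $(1-q\Q)\partial_\lambda\Q'=\dot\Q(N^{-1}+q\Q')+\partial_\lambda\mathcal E$. Replace $\Q$ by $P$ on the left and $\Q'$ by $\tilde P_{\tilde N}$ on the right to get the formula for $\mathcal T\dot\Q$. The last formula follows in the same way from $NG[P]P(P-1)G[P]=P_N(P_N-1)$.
\end{proof}

Let $C_0$ be a large constant, exceeding twice the first constant in the starred bound of (i). Let $\mathcal K$ be the class of Markov kernels which are local with radius $10r$ and satisfy $\norm{P-H}_x\leq C_1\eta$ and $\norm P_x^*\leq C_1$ for all $x$ and $\xi$. Here $C_1$ is a large multiple of $C_0$. Put $\mathcal I=[\ep^{11/10},\ep^{6/25}]$.

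\begin{prop}\label{big}
For $P\in\mathcal K$ there are numbers $N_j=M^2(1+O_\prec(\eta))$ and $\lambda^{(j)}\prec\eta$, for $j\leq2K$, such that the kernels $P^{(0)}=P$, $P^{(j+1)}=\mathcal R_{N_j}P^{(j)}$ satisfy
\begin{equation}\label{ej}
\norm{P^{(j)}-\Q(\lambda^{(j)},M^{-j})}\prec e_j:=\eta M^{-j/4}+M^C\eta^{21}.
\end{equation}
Put $N=N_0\cdots N_{K-1}$, $\lambda'=\lambda^{(K)}$ and $\bar P=P^{(K)}$. On an overwhelming event, $\norm{P^{(j)}}^*\leq C_0$ for $j\geq1$, and
\begin{equation}\label{reset}
\norm{\bar P-\Q(\lambda',\Lambda^{-1})}\leq\tfrac12\eta^{20}\quad\text{in the norm with the original }\delta.
\end{equation}
If moreover $\norm{P-\Q(\lambda,\Lambda^{-1})}\prec\eta^{20}$ with $\lambda\in\mathcal I$, then
\begin{equation}\label{flow}
\frac N{\Lambda^2}=1-(1-\kappa)\lambda^2\log\Lambda+O_\prec(\lambda^4+\ep^2),\qquad\frac{\lambda'}\lambda=1+(\ep-\lambda^2)\log\Lambda+O_\prec(\lambda^4+\ep^2).
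\end{equation}
If instead $\norm{P-H}\prec\gamma$, then $\lambda'=\m(P-H)+o(\gamma)$.
\end{prop}

\begin{proof}
Start with $\lambda^{(0)}=0$. With $Z=P^{(j)}-\Q(\lambda^{(j)},M^{-j})$, set
$$N_j=M^2(1-\dd(Z)),\qquad\lambda^{(j+1)}=M^\ep(\lambda^{(j)}+\m(Z)).$$
We have $\dot\Q=Q_1+O_\prec(\eta)$. A resolvent $P$ at time $t$ satisfies $t\partial_tP=P(P-1)$, so also $\partial_t\Q=\Theta_0+O_\prec(\eta)$. These choices therefore absorb the two explicit terms in Proposition \ref{small}(iii). The error passes from $e$ to $M^{-1/4}e+M^C\eta^{21}$. This proves (\ref{ej}) and the last assertion.

The starred bounds follow from Proposition \ref{small}(i). A function with $\abs\varphi_\delta\leq1$ is the sum of a function bounded in $C^{1/2}$ and a function of size $C\delta^{1/2}=C\eta^{22}$. Apply (\ref{ej}) to the first, and the starred bounds to the second. This gives (\ref{reset}).

For (\ref{flow}), apply Proposition \ref{small}(iii) $K$ times to the reference $\Q(\lambda,\Lambda^{-1})$, with the same $N_j$ and no adjustment. Errors do not grow, in the sense of $\prec$. With $t=N/\Lambda^2$ we obtain
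$$\norm{\Q(\lambda\Lambda^\ep,\Lambda^{-2},t)-\Q(\lambda',\Lambda^{-1})}\prec\eta^{20}=\ep^4.$$
Compare the two sides using (\ref{marg}). First $\lambda'/\lambda\to1$. Next $\abs{t-1}\prec\lambda^2$ and $\abs{\lambda'/\lambda-1}\prec\lambda^2+\ep$. Finally, up to errors $O_\prec(\lambda^4+\ep^2)$,
$$t=1-\lambda^2(\mathsf a_{\Lambda^{-2}}-\mathsf a_{\Lambda^{-1}}),\qquad\lambda'/\lambda=t+\ep\log\Lambda+\lambda^2(\mathsf b_{\Lambda^{-2}}-\mathsf b_{\Lambda^{-1}}).$$
Now use (\ref{loop}).
\end{proof}

\section{The Inductive Framework}\label{ind}

Level $n$ has unit of length $L_n=\Lambda^n$ and a unit of time $T_n$, with $T_0=1$. The times $T_n$ and the strengths $\lambda_n$ are defined inductively below. Statements about a level are made in its units.

Run an independent Poisson clock of rate one. A \emph{step} from $x$ follows the diffusion until the clock rings or the path leaves $B_r(x)$. Let $P_n$ be the kernel of a step. The point $x$ is \emph{good} if a step from any point of $B_2(x)$ ends without a ring with probability at most $\Lambda^{-1}$, and
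\begin{equation}\label{good}
\norm{P_n-H}_x\leq\eta,\qquad\norm{P_n}_x^*\leq2C_0,\qquad\norm{P_n-\Q^\circ(\lambda_n,\Lambda^{-1})}_x\leq\eta^{20}.
\end{equation}
The last condition is omitted for $n=0$. Other points are \emph{bad}. Goodness is determined by the field in $B_{2r}(x)$. Put $A=10d$. The statement to be propagated is the following.

\begin{con}\label{control}
The probability that $B_1$ contains a bad point of level $n$ is at most $\Lambda^{-A-1}$. If $n\geq1$, then $\lambda_n\in\mathcal I$.
\end{con}

At level zero, $P_0=H+Hb\cdot DH+O(\gamma^2)$. So every point is good, and $\m(P_0-H)=\gamma\m(\Phi)+o(\gamma)$. Put $\hat P_0=P_0$.

Given $\hat P_n\in\mathcal K$, apply Proposition \ref{big} to it, and set $T_{n+1}=NT_n$ and $\lambda_{n+1}=\lambda'$. Let $\chi$ be the distance to the bad points of level $n+1$, truncated at one. Let $\bar\chi$ be the same function for the points at which $\bar P$ violates (\ref{good}). Define
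$$\hat P_{n+1}=\chi P_{n+1}+(1-\chi)\big(\bar\chi\bar P+(1-\bar\chi)H^\circ\big).$$
This kernel belongs to $\mathcal K$, and it agrees with $P_{n+1}$ at distance at least one from the bad points. By (\ref{reset}), if $\lambda_{n+1}\in\mathcal I$, then
\begin{equation}\label{hat}
\norm{\hat P_{n+1}-\Q(\lambda_{n+1},\Lambda^{-1})}\prec\eta^{20}.
\end{equation}
This bound is uniform in $n$, since (\ref{reset}) is uniform on $\mathcal K$.

The last part of Proposition \ref{big} gives $\lambda_1\in\mathcal I$. By (\ref{hat}) and (\ref{flow}), $\lambda_n$ stays in $\mathcal I$ and moves towards $\sqrt\ep$. Thus there is $n_*=n_*(\ep)$ such that, for $n\geq n_*$,
\begin{equation}\label{settle}
\abs{\lambda_n-\sqrt\ep}\leq e_*:=\ep^{7/5},\qquad\frac{T_{n+1}}{T_n}=\Lambda^2\big(1-(1-\kappa)\ep\log\Lambda+O(\ep^{3/2})\big).
\end{equation}
All these objects are therefore defined for every $n$. What remains is the probability bound in Control \ref{control}, which connects them with the diffusion.

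Fix a level, and omit the index $n$ from the kernels. Let $\mathcal G$ be the overwhelming event on which, throughout $B_{\Lambda^2}$, we have $\norm{P^{(j)}-H}_x\leq\eta^{3/4}$ for $j\leq2K$, together with the tail bounds, the starred bounds, (\ref{reset}) and $\norm{\Q(\lambda',\Lambda^{-1})-H}_x\leq\eta/2$. Chains are stopped on leaving $B_{\Lambda^2/2}$.

\begin{prop}\label{barrier}
On $\mathcal G$, for $M\leq s\leq\Lambda^{3/2}$, the chain with kernel $\hat P$ has the following properties.
\begin{enumerate}
\item[(i)] From $x$, it enters $B_s(y)$ with probability at most $(2s/\abs{x-y})^{1/2}$.
\item[(ii)] It leaves a ball of radius $s$ after at most $Cs^2$ steps on average.
\item[(iii)] From $B_{7s}(y)$, it enters $B_s(y)$ before leaving $B_{13s}(y)$ with probability at least $2c_1$, where $c_1=c_1(d)>0$.
\end{enumerate}
\end{prop}

\begin{proof}
A step of $P^{(j)}$ is a stopped piece of the chain. Its range is at most $r^CM^j$, and it has at most $CM^{2j}$ steps on average. Let $f$ vary on the scale $R$, with $M^{j+1}\leq R<M^{j+2}$. By Taylor's formula, the mean increment of $f$ over such a step is $\frac12M^{2j}\Delta f$, up to an error of relative order $r^C(\eta^{3/4}M^2+M^{-1})=o(1)$. Use optional stopping with $\abs{x-y}^{-1/2}$, $\abs{x-y}^2$ and $\abs{x-y}^{-d}$ respectively. In (i), choose $j$ according to the current distance from $y$. The first function is strictly superharmonic because $d\geq3$.
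\end{proof}

Let $m$ be a large constant, fixed in Section \ref{time}. Let $\mathcal S_n$ be the event that $\mathcal G$ holds and the bad points in $B_{\Lambda^2}$ can be covered by $m$ balls of radius $M$. If they cannot, there are $m+1$ bad points at mutual distance at least $M$. By Proposition \ref{cor}, Theorem \ref{BL} applies to these points with $p=2$. Hence Control \ref{control} gives
\begin{equation}\label{Sprob}
\P(\mathcal S_n^c)\leq\Lambda^{-Am/4}.
\end{equation}

A \emph{modification} in a ball is any bounded Lipschitz drift which agrees with $b$ outside that ball. On $\mathcal S_n$ we allow an arbitrary modification in one unit ball, and keep $\hat P$ unchanged. The \emph{holes} are the $m+1$ balls of radius $2M$ concentric with the covering balls and with this unit ball.

Cut the path into moves as follows. From a point outside the holes, make a step; it has kernel $\hat P$. From a point in a hole, make a \emph{jump}: run until the path leaves a ball about this point, with radius in $[M^2/4,M^2/2]$, whose boundary is at distance at least $M^2/(20m+20)$ from the holes. Such a radius exists by counting. Mark each step which ends with a ring, independently with probability $1/N$. Let $\sigma$ be the end of the first marked step. Write $Y_k$ for the starting points of the steps, and $h$ for a bound on the mean duration of the jumps.

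\begin{prop}\label{holes}
On $\mathcal S_n$ the following hold.
\begin{enumerate}
\item[(i)] The mean number of jumps is at most two. A ball of radius $R\in[M^2,\Lambda^{3/2}]$ is left after at most $CR^2$ steps on average.
\item[(ii)] The probability of moving $r\Lambda$ before time $\sigma$ is negligible.
\item[(iii)] Let $\psi$ be bounded, with oscillation at most $\omega$ on balls of radius $M^2$. Put $F=(1-q\hat P)\psi$. Then
$$E_x\sum_{\text{steps before }\sigma}F(Y_k)=\psi(x)+O(\omega+\Lambda^{-1}\sup\abs\psi).$$
If the sum is instead stopped at any stopping index, no later than the exit from a ball of radius $R$ as in (i), its mean is at most $C(1+R^2/N)\sup\abs\psi$ in absolute value.
\item[(iv)] If $\abs\varphi\leq1$, then $\abs{E_x\varphi(X_\sigma)-\hat P_N\varphi(x)}\leq C\Lambda^{-1/3}$. The time $\sigma$ agrees with an independent exponential time of mean $N$, except with probability $2h/N$.
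\end{enumerate}
\end{prop}

\begin{proof}
After a jump, the probability of ever returning to a hole is $O(M^{-1/2})$, by Proposition \ref{barrier}(i). With Proposition \ref{barrier}(ii), this proves (i).

For (ii), the ball $B_{r\Lambda}(x)$ contains a concentric annulus of width $r\Lambda/(4m+4)$ which is free of holes. Start on its middle sphere. A mark occurs within $2r_1N$ steps, except with probability $\exp(-r_1)$. Except with negligible probability, these steps are covered by $4r_1$ steps of $P^{(K)}$. Those move at most $8r_1^2\Lambda$, which is $o(r\Lambda)$.

For (iii), write $F=(1-\hat P)\psi+N^{-1}\hat P\psi$. The first part telescopes in the mean, and each jump contributes at most $\omega$. This gives the bound for a general stopping index. Up to time $\sigma$, the first part gives $\psi(x)-E_x\psi(X_\sigma)+O(\omega)$. A step is marked and ends in $dy$ with probability $N^{-1}\hat P(\cdot,dy)$, up to $(N\Lambda)^{-1}$ in total variation. There are at most $2N$ steps on average. So the second part gives $E_x\psi(X_\sigma)+O(\Lambda^{-1}\sup\abs\psi)$.

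For (iv), take $\psi=\hat P_N\varphi$, so that $F=N^{-1}\hat P\varphi$. The starred bound for $\bar P$ gives $\omega\leq C(M^2/\Lambda)^{1/2}\leq\Lambda^{-1/3}$. Finally, if the rings during jumps are also marked with probability $1/N$, then the first mark occurs at an exponential time of mean $N$.
\end{proof}

\section{An Upper Bound for the Exit Time}\label{time}

It remains to bound the time spent in the holes. In this section Control \ref{control} is assumed at the levels up to $n$. Lengths are in the original units, and $\rho_j=M^2L_j$.

\subsection{The Cost of Escaping}

Let $s_0$ be the least power of two above $M^{3/2}$. A \emph{node} is a pair $v=(y,s)$, where $s$ is a power of two in $[s_0,\Lambda^{3/2}L_n]$ and $y\in(s/d)\mathbb Z^d$. It is \emph{open} if, from every point of $B_s(y)$ and for every unit vector $\nu$, the diffusion enters $B_s(y+5s\nu)$ before leaving $B_{20s}(y)$ with probability at least $c_1$. Otherwise it is \emph{closed}. Nodes of scale $s_0$ are open, since $\gamma s_0$ is small.

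For a general node choose a level $j$ with $M^{3/2}\leq s/L_j\leq\Lambda^{3/2}$. Suppose that $\mathcal G$ holds around $y$ and that there is no bad point. Then the node is open for every modification in any ball of radius $c_0s$, if $c_0$ is a small constant. Indeed, one of the spheres $\partial B_s(y)$, $\partial B_{2s}(y)$ is at distance at least $s/2$ from the center of that ball. The path reaches this sphere, and parts (i) and (iii) of Proposition \ref{barrier} apply from there. The excluded event has probability at most $\pi:=\Lambda^{-1}$.

\begin{prop}\label{nodes}
Let $\Gamma$ be a finite set of nodes. Suppose that each ball of radius $R$ contains at most $C(1+R/s)$ centers of nodes of $\Gamma$ of scale $s$. Then all nodes of $\Gamma$ are closed with probability at most $\pi^{c\abs\Gamma}$.
\end{prop}

\begin{proof}
Keep a fixed fraction of $\Gamma$, so that distinct scales differ by a factor at least $1000/c_0$, and distinct nodes of scale $s$ are at distance at least $1000s$. Let the parent of $w$ be the node $v$ of least scale $s_v>s_w$ such that $\abs{y_w-y_v}\leq60s_v$, if there is one. The descendants of a node $u$ lie within $61s_u$ of $y_u$. If $s_w<s_v$ and $\abs{y_w-y_v}\leq50s_v$, then $w$ descends from $v$. To see this, follow the ancestors of $w$. They stay within $60s_v$ of $y_v$ until they reach the scale $s_v$, and there only $v$ is available.

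At least half of the nodes in a forest have at most one child. Keep only these. If $v$ has the child $u$, let $\mathcal E_v$ be the event that $v$ is closed for some modification in $B_{c_0s_v}(y_u)$. Put $U_v=B_{21s_v}(y_v)\setminus\overline B_{c_0s_v/2}(y_u)$. If $v$ has no child, omit the small ball. The event $\mathcal E_v$ holds whenever $v$ is closed. It belongs to $\mathcal F(U_v)$ and has probability at most $\pi$.

The center of every smaller node is at distance at least $cs_v$ from $U_v$. So Proposition \ref{cor} gives, for $s_w\leq s_v$,
$$\corr(U_w,U_v)\leq C(s_w/s_v)^\alpha(1+\abs{y_w-y_v}/s_v)^{-2\alpha}.$$
For fixed $v$, the last factor has sum at most $Cs_v/s$ over the nodes of scale $s\leq s_v$. For fixed $w$, it has bounded sum over the nodes of any one larger scale. Since $\alpha>1/2$, the Schur test with weights $s_v^{1/2}$ bounds the norm of the correlation matrix by a constant. Apply Theorem \ref{BL} to the events $\mathcal E_v$.
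\end{proof}

Cut the path into pieces, each ending when it has moved $\rho_n/2$. Let $\mathcal N_n$ be the supremum, over starting points, of the mean number of pieces begun before leaving $B_{\rho_{n+1}}$. Let $\mathcal N_n^*$ be its supremum over all modifications in all balls of radius $L_n$.

\begin{prop}\label{pieces}
There is $C_2=C_2(d,\kappa)$ such that, for each $p$ and all $\ep$ small in terms of $p$, one has $\norm{\mathcal N_n^*}_p\leq\Lambda^{C_2}$.
\end{prop}

\begin{proof}
Write $\rho=\rho_n$, and let $y_1$ be the center of the modified ball. We count the pieces begun in a ball $B_{\rho/100}(y_2)$. After such a piece, let the path leave $B_{\rho/20}(y_1)$ if it is there. It is then at a point $x_0$ with $\abs{x_0-y_1}\geq\rho/20$ and $\abs{x_0-y_2}\geq\rho/3$. Since $d\geq3$, there is a unit vector $\nu$ orthogonal to $y_1-x_0$ and $y_2-x_0$.

At a point $x$, put $t=(x-x_0)\cdot\nu$, and let $s(x)$ be the largest power of two below $(t+\rho/20)/300$. Let $v(x,s)$ be the node of scale $s$ nearest to $x$. Use the largest $s\leq s(x)$ for which $v(x,s)$ is open in the unmodified environment, and attempt the move in direction $\nu$. A successful move advances by at least $3s$ and has slope at most $3/7$. So a string of successes avoids both the modified ball and $B_{\rho/100}(y_2)$. Stop when $t\geq3\rho_{n+1}$.

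Let $J$ be the largest possible number of moves, over all $x_0\in B_{2\rho_{n+1}}$, all $\nu$ and all successful trajectories. Each try escapes with probability at least $c_1^J$. Summing over a cover by balls of radius $\rho/100$ gives $\mathcal N_n^*\leq\Lambda^{d+1}c_1^{-J}$.

At most $C\log\Lambda$ moves have $s=s(x)$. Let $\Gamma$ consist of the nodes $v(x,s')$ with $s<s'\leq s(x)$, over all other moves. These nodes are closed. Each such move is charged to $v(x,2s)$, and no node is charged more than $C$ times. So the number of moves is at most $C(\abs\Gamma+\log\Lambda)$.

The trajectory lies on a Lipschitz graph, so Proposition \ref{nodes} applies to $\Gamma$. Join two nodes if their balls $B_{20s}(y)$ meet and their scales differ by at most a factor of two. This graph has bounded degree. Together with the $O(\log\Lambda)$ nodes $v(x,s(x))$, the set $\Gamma$ is connected, and there are at most $\Lambda^{d+1}$ choices for its first node. So there are at most $\Lambda^CC^k$ possible sets $\Gamma$ of size $k$. Therefore
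$$\P\big(J>C(k+\log\Lambda)\big)\leq\Lambda^C\sum_{k'\geq k}(C\pi^c)^{k'}.$$
Since $\pi\to0$ with $\ep$, the claim follows.
\end{proof}

\subsection{Propagation Through the Scales}

The \emph{children} at level $j$ of a point $y$ are the points of $y+(\rho_j/4d)\mathbb Z^d$ within distance $\frac32\rho_{j+1}$ of $y$. There are at most $\Lambda^{2d}$ of them. The next proposition will also be used for a pair of drifts. In that case both may be modified, and $\mathcal N_j$ is the sum of their two counts.

\begin{prop}\label{cascade}
Let $40d\leq p\leq80A$. Let $W_j(y)\geq1$ be stationary functionals of the drift in $B_{2\rho_j}(y)$, with $\norm{W_0}_{4p}\leq a$. Write $\overline W_j$ for the maximum of $W_j$ over the children of the origin. Suppose that for each $j<n$, and for every modification in any ball of radius $L_j$,
\begin{equation}\label{rec}
W_{j+1}(0)\leq\Lambda\mathcal N_j\overline W_j\ \text{ always},\qquad W_{j+1}(0)\leq a+\Lambda^{-1/4}\overline W_j\ \text{ on }\mathcal S_j,
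\end{equation}
where the events $\mathcal S_j$ satisfy (\ref{Sprob}). If $m$ is a sufficiently large constant, then $\norm{W_n}_p\leq2a$.
\end{prop}

\begin{proof}
Let $V_j(y,y')$ be the least $V\geq0$ such that $W_{j+1}(y)\leq a+V\max W_j$ for every modification in $B_{L_j}(y')$. The maximum is over the children of $y$. By (\ref{rec}), Proposition \ref{pieces} and H\"older's inequality,
$$\norm{V_j}_{4p}\leq\Lambda^{-1/4}+2\Lambda^{1+C_2}\Lambda^{-Am/(32p)}\leq2\Lambda^{-1/4},$$
provided $m$ is large in terms of $C_2$. This fixes $m$.

Starting from $y_n=0$, choose successively the maximizing children $y_{n-1},\ldots,y_0$, and put $y_{-1}=y_0$. Then
$$W_n(0)\leq a\sum_{i=1}^n\prod_{j=i}^{n-1}V_j(y_{j+1},y_{j-1})+W_0(y_0)\prod_{j=0}^{n-1}V_j(y_{j+1},y_{j-1}).$$
Now fix a deterministic chain of children. For $j\geq1$, the factor $V_j$ depends on the field in $B_{3\rho_{j+1}}(y_{j+1})\setminus\overline B_{L_j/2}(y_{j-1})$. The factors of index at most $j-2$ depend on the field in $B_{6\rho_{j-1}}(y_{j-1})$, deep inside the removed ball. Here $W_0$ is regarded as the factor of index $-1$.

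By Proposition \ref{cor}, the regions of indices $i\leq j-2$ and $j$ have correlation at most $4^{i-j}$. Apply Cauchy--Schwarz to separate the even and odd indices, and then Theorem \ref{BL} with exponent two. The $L^p$ norm of each product is at most the product of the $L^{4p}$ norms. A product with $k$ factors $V_j$ involves at most $\Lambda^{4dk}$ chains. Hence $\norm{W_n}_p\leq a\sum_{k\geq0}(2\Lambda^{4d/p-1/4})^k\leq2a$.
\end{proof}

Let $h_j(y)$ be the supremum, over starting points, of the mean exit time from $B_{\rho_j}(y)$, in units of $T_j$.

\begin{thm}\label{induction}
Control \ref{control} holds for every $n$, and $\norm{h_n}_{80A}\leq CM^4$.
\end{thm}

\begin{proof}
Assume Control \ref{control} up to level $n$, and put $W_j=\max(1,h_j/M^4)$. Then $W_0\leq C$, since $\gamma M^2$ is small. Each piece of the path lies in the ball of radius $\rho_j$ about a child. This gives the first bound in (\ref{rec}). On $\mathcal S_j$, Proposition \ref{holes}(i) gives $Nh_{j+1}\leq CM^4\Lambda^2+2M^4\overline W_j$, which implies the second. Thus $\norm{W_n}_{80A}\leq C$.

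Outside an event of probability at most $\Lambda^{-A-1}$, the event $\mathcal S_n$ holds and $\overline W_n\leq\Lambda$. Then parts (ii) and (iv) of Proposition \ref{holes} apply to all starting points within $3L_{n+1}$ of the origin. They show that a step of level $n+1$ ends without a ring with probability at most $\Lambda^{-1}$, and that $P_{n+1}$ is within $\Lambda^{-1/4}$ of $\bar P$ in total variation. For the first claim, note that the exponential time occurs no later than $\sigma$. Since $\Lambda^{-1/4}\delta^{-1/2}=o(\eta^{20})$, the bounds in $\mathcal G$ give (\ref{good}) at level $n+1$ on the unit ball.
\end{proof}

\section{The Comparison of Two Environments}\label{comp}

Consider two environments satisfying (\ref{steady}), built from the same field but possibly at different microscopic lengths. Objects belonging to the second carry a tilde. Suppose that the two sequences of lengths $L_n$ eventually coincide. Relabel the levels so that level zero is a common level at which (\ref{settle}) holds for both. Each diffusion keeps its own unit of time. Put
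$$\Q=\Q(\sqrt\ep,\Lambda^{-1}),\qquad\Theta=\Q(\Q-1).$$
At every level, $\hat P$ and $\hat{\tilde P}$ are at distance $\prec e_*$ from $\Q$.

\subsection{The Linearized Step}

Run the construction of Proposition \ref{big} for both kernels. By Proposition \ref{small}(iii) and induction on $j$, the two sequences $P^{(j)}$, $\lambda^{(j)}$ and $N_j/M^2$ differ by $O_\prec(e_*)$. Given a kernel $Z$, let $Z_0=Z$ and $Z_{j+1}=\mathcal TZ_j$, where $\mathcal T$ is formed from $P^{(j)}$ and $\tilde P^{(j)}$. Up to rescaling and negligible errors, $Z_K=NG[\hat P]ZG[\hat{\tilde P}]$.

\begin{prop}\label{tangent}
Let $Z$ be admissible with $Z1=0$ and $\norm Z^*\prec1$. For $j\leq K$, one has $\norm{Z_j}\prec1$, and the total variation of $Z_j$ is $\prec M^C$. There are numbers $a(Z),\beta(Z)\prec1$ such that
\begin{equation}\label{ZK}
\norm{Z_K-a(Z)\dot\Q-\beta(Z)\Theta}\prec M^Ce_*.
\end{equation}
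Moreover $a(\dot\Q)=1-2\ep\log\Lambda+O_\prec(M^Ce_*)$.
\end{prop}

\begin{proof}
The first bound is Proposition \ref{small}(ii). By (\ref{alg}), before rescaling,
$$Z_{j+1}=G[P^{(j)}]Z_j\big(N_j/\tilde N_j+N_j\tilde q\,\tilde P^{(j+1)}\big).$$
The starred norm of $\tilde P^{(j+1)}$ is bounded. So the total variation at most doubles, apart from an added term $\prec M^C$.

Let $\Q_j=\Q(\lambda^{(j)},M^{-j})$. Write $Z_j=a_j\dot\Q_j+\beta_j\Q_j(\Q_j-1)+Z_j^\perp$, starting from $a_0=\beta_0=0$. Apply Proposition \ref{small}(iii) to the first two terms and Proposition \ref{small}(ii) to the third. Add the two explicit terms produced by the latter to $a_{j+1}$ and $\beta_{j+1}$. If $\norm{Z_j^\perp}\prec e$, this gives
$$\norm{Z_{j+1}^\perp}\prec M^{-1/4}e+M^C(e_j+e_*),$$
with $e_j$ as in (\ref{ej}). Since $\Q_K=\Q+O_\prec(e_*)$, this proves (\ref{ZK}).

Take $Z=\dot\Q$, and put $\lambda=\sqrt\ep$ and $t=N/\Lambda^2$. Iterating Proposition \ref{small}(iii) with no adjustment gives $Z_K=\Lambda^\ep\dot\Q(\lambda\Lambda^\ep,\Lambda^{-2},t)+O_\prec(M^Ce_*)$. Also $\dd(\Theta)=1+O_\prec(\lambda)$ and $\m(\Theta)=\lambda+O_\prec(\lambda^2)$. Apply $\m$ and $\dd$ to the two expressions for $Z_K$, using the derivative of (\ref{marg}):
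\begin{align*}
\Lambda^\ep t(1+3\ep\mathsf b_{\Lambda^{-2}})&=a(1+3\ep\mathsf b_{\Lambda^{-1}})+\beta(\lambda+O_\prec(\ep))+O_\prec(M^Ce_*),\\
2\lambda\mathsf a_{\Lambda^{-2}}&=2a\lambda\mathsf a_{\Lambda^{-1}}+\beta(1+O_\prec(\lambda))+O_\prec(M^Ce_*).
\end{align*}
By (\ref{loop}), $\beta=2(1-\kappa)\lambda\log\Lambda+O_\prec(\ep)$. Then, by (\ref{settle}),
$$a=1+\big(1-(1-\kappa)-3\kappa-2(1-\kappa)\big)\ep\log\Lambda+O_\prec(M^Ce_*).\qedhere$$
\end{proof}

The direction $\dot\Q$ therefore contracts. The direction $\Theta$ is a change of the unit of time, and will be removed by changing a constant.

\subsection{The Approximation Error}

A \emph{test function} on a ball is a bounded $C^2$ function $u$ for which $f=\tilde{\mathcal L}u$ is Lipschitz. Along the path of the first diffusion, in the units of level $n$, put
$$\mathcal A_t[u]=u(X_t)-u(X_0)-\varrho_n\int_0^tf(X_s)\,ds.$$
Here $\varrho_n=\tc_nT_n/\tilde T_n$, where $\tc_n$ is the current guess for the ratio of the two clocks. We start with $\varrho_0=1$, $a_0=0$, and set $\Delta_n=(1-\ep)^n$.

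Let $Z(x)[u]$ be the mean of $\mathcal A[u]$ at the end of a step from $x$. The point $x$ is \emph{matched} if, for all test functions on $B_{20r}(x)$,
\begin{equation}\label{match}
\abs{Z(x)[u]-a_n\dot\Q^\circ(u-f)(x)}\leq\ep^{6/5}\Delta_n[u],\qquad[u]=\osc u+\sup\abs f+\Lip f.
\end{equation}
A \emph{defect} is a point which is unmatched, or bad for one of the environments.

Let $W_n(y)$ be the least $W\geq1$ such that $h_n(y),\tilde h_n(y)\leq WM^4$ and
\begin{equation}\label{Wdef}
\abs{E_x\mathcal A_\tau[u]}\leq\Delta_n\big(W\osc u+W^2M^4(\sup\abs f+M^2\Lip f)\big).
\end{equation}
This is required for all test functions on $B_{2M^2}(y)$, all $x\in B_{M^2}(y)$, and all stopping times $\tau$, possibly randomized, up to the exit from $B_{M^2}(y)$. The square on $W$ is needed because a trap enlarges both the error and the oscillation of $u$.

\begin{thm}\label{contract}
There are numbers $a_n$ and $\tc_n$ such that, for all $n$, one has $\abs{a_n}\leq\Delta_n$, the ball $B_1$ contains a defect with probability at most $\Lambda^{-A}$, and $\norm{W_n}_{20A}\leq2/\ep$. There is $n_1=n_1(\ep)$ such that $\frac12\leq\varrho_n\leq\frac32$ for $n\geq n_1$. The $\tc_n$ converge to some $\tc>0$, and $\abs{\tc_n/\tc-1}\leq C(\ep)\Delta_n$ for $n\geq n_1$.
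\end{thm}

\begin{proof}
\emph{The first level.} Put $\varphi=u-f$. At a point which is good for the second environment, Dynkin's formula gives
\begin{equation}\label{dynkin}
u=\tilde P\varphi+O(\Lambda^{-1}\sup\abs f).
\end{equation}
Suppose that all points of $B_{3r}(x)$ are good for both environments. The starred bound in (\ref{good}) then shows that $\varphi$, minus a constant, has $\delta$-norm at most $C[u]$ on $B_{2r}(x)$. Also $Z(x)[u]=(P-\tilde P)\varphi(x)+O(\Lambda^{-1}[u])$. On an overwhelming event, both kernels are within $Me_*$ of $\Q$. Since $Me_*=o(\ep^{6/5})$, the point $x$ is then matched. This gives the probability bound at level zero. Moreover $W_0\leq C(1+h_0+\tilde h_0)$, so $\norm{W_0}_{80A}\leq1/\ep$ by Theorem \ref{induction}.

Now assume the bounds on $a_j$ and on the defects for $j\leq n$, and write $\Delta=\Delta_n$.

\emph{Extension of the error to a kernel.} Let $x$ not be a defect. The mean increment of $u$ over a step of the second diffusion equals the mean of $f$ at the ring. So $\abs{f(x)}\leq C(\osc u+r\Lip f)$, and hence $[u]\leq C(\osc\varphi+r\Lip f)$.

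By (\ref{match}) and the Hahn--Banach theorem, there is a signed measure $\hat Z(x,\cdot)$ on $\overline B_{20r}(x)$ with total mass zero and total variation at most $C\ep^{6/5}\Delta$, such that for all test functions
\begin{equation}\label{HB}
\abs{Z(x)[u]-(a_n\dot\Q^\circ+\hat Z)\varphi(x)}\leq C\Delta r\Lip f.
\end{equation}
These measures form a convex, weakly compact set. Choose the unique one of least $H^{-d}$ norm, and put $\hat Z=0$ at the defects. This choice is measurable, local and covariant.

The function $\hat Z\varphi$ need not be regular in $x$, so we put
$$Z_0=a_n\dot\Q^\circ+q\hat P\hat Z.$$
Then $\norm{\hat P\hat Z}^*\leq C\ep^{6/5}\Delta$. Apply Proposition \ref{tangent} to the two terms. We obtain numbers $a_{n+1}$ and $\beta$ such that
\begin{equation}\label{out}
\norm{Z_K-a_{n+1}\dot\Q-\beta\Theta}\prec M^Ce_*\Delta,\qquad\abs\beta\leq M\Delta,
\end{equation}
and
$$\abs{a_{n+1}}\leq\big(1-2\ep\log\Lambda+O_\prec(\ep^{6/5})\big)\Delta\leq\Delta_{n+1}.$$
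Define $\tc_{n+1}$ by $\varrho_{n+1}=\varrho_nN/\tilde N+\beta$.

Redefine $\mathcal S_n$ to be the following event. The defects in $B_{\Lambda^2}$ are covered by $m$ balls of radius $M$; $\mathcal G$ holds for both environments; and the finitely many $\prec$ bounds for the $Z_j$, $\Q$, $\dot\Q$ and $\Theta$ hold throughout $B_{\Lambda^2}$ with a loss of at most $M$. Then (\ref{Sprob}) still holds, and Proposition \ref{holes} applies to both diffusions with common holes.

\emph{Regularity of a test function.} Work on $\mathcal S_n$, allowing a modification in a unit ball. Write $W=\overline W_n$. Let $u$ be a test function on $B_{2R}$, where $10r\Lambda\leq R\leq M^2\Lambda$. Subtract a constant from $u$, and put
$$\abs u=\osc u+\tilde N(\sup\abs f+\Lambda\Lip f),\qquad\omega=\Lambda^{-1/3}\abs u+WM^4\sup\abs f.$$
Extend $u$ boundedly and $f$ as a Lipschitz function. By the tail bounds, the choice of extension produces only negligible relative errors below. Put
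$$\varphi'=u-\tilde Nf,\qquad\bar u=\hat{\tilde P}_{\tilde N}\varphi',\qquad\varphi_1=\bar u-\tilde Nf.$$
Thus $\varphi'$ is the analogue of $\varphi$ at the next level. In the units of that level, $\abs{\varphi_1}_{\delta/\Lambda}\leq C\abs u$.

Apply Dynkin's formula to the second diffusion up to its first mark. The integral of $f$ over the steps has mean $\tilde N\tilde E_xf(X_\sigma)$. The integral over the jumps has mean at most $2WM^4\sup\abs f$. So Proposition \ref{holes}(iv) gives
\begin{equation}\label{reg}
\abs{u-\bar u}\leq C\omega\quad\text{on }B_{R+5r\Lambda}.
\end{equation}
In particular, $u$ and $\varphi$ oscillate by at most $C\omega$ on balls of radius $2M^2$ there.

\emph{The effect of the holes on the main term.} Write $G=G[\hat P]$ and $\tilde G=G[\hat{\tilde P}]$, and let $w=\varphi-\tilde G\varphi_1$. By (\ref{alg}), $w=\tilde q(u-\bar u)+\tilde G(u-\bar u)$, so $\abs w\leq C\omega$. Outside the holes, (\ref{dynkin}) gives $\abs{(1-\hat{\tilde P})w}\leq C\omega/\tilde N$. We claim that
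\begin{equation}\label{wclaim}
\abs{NGZ_0w}\leq M^C\Delta\omega\quad\text{on }B_{R+2r\Lambda}.
\end{equation}

Let $N^{(j)}=N_0\cdots N_{j-1}$. Let $F_j$ be the function in (\ref{wclaim}) with $N^{(j)}$ in place of $N$. Then $F_j=Z_jw_j$, where $w_j=w+(\tilde N^{(j)}-1)(1-\hat{\tilde P})w$. Outside the holes $\abs{w_j}\leq C\omega$. The total variation bound for $Z_j$ therefore gives $\abs{F_j}\leq M^C\Delta\omega$ at distance more than $CrM^j$ from the holes.

Also $F_{j+1}=N_jG[P^{(j)}]F_j$. For $j\geq1$, the chain with kernel $P^{(j)}$ makes on average at most $r^C$ visits within $CrM^j$ of the holes before its geometric time. Indeed, this is true for $H$ because $d\geq3$, and $N_j(G[P^{(j)}]-G[H])$ is small on smooth bumps. Hence
$$\sup\abs{F_{j+1}}\leq M^C\Delta\omega+r^C\sup\abs{F_j}.$$
At each stage the region shrinks by $O(r_1M^{j+1})$. For $j=1$ we use the trivial bound $\sup\abs{F_1}\leq N_0\sup\abs{F_0}\leq M^C\Delta\omega$. Since $r^{CK}\leq M$, this proves (\ref{wclaim}).

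Now define $\psi=\hat Z\varphi+NGZ_0\varphi$. Then
\begin{equation}\label{psi}
(1-q\hat P)\psi=(a_n\dot\Q^\circ+\hat Z)\varphi,\qquad\psi=Z_K\varphi_1+O(M^C\Delta\omega).
\end{equation}
So $\abs\psi\leq M^C\Delta(\abs u+\omega)$, and $\psi$ oscillates by at most $M^C\Delta\omega$ on balls of radius $M^2$.

\emph{Summing the errors.} Cut the path of the first diffusion into steps and jumps. By (\ref{HB}) and (\ref{psi}), a step contributes $(1-q\hat P)\psi+O(\Delta r\Lip f)$ to the mean of $\mathcal A[u]$. There are at most $CM^4\Lambda^2$ steps on average before leaving $B_R$, so the terms in $\Lip f$ total $M^C\Delta\abs u/\Lambda$.

A jump, or the part of any move which follows a stopping time, lies in the ball of radius $M^2$ about a child. By (\ref{Wdef}) and (\ref{reg}), it contributes at most
$$\mathcal J=C\Delta\big(W\omega+W^2M^4(\sup\abs f+M^2\Lip f)\big).$$
For a stopping time $\tau$, complete the move in which it falls and then subtract the added part. Proposition \ref{holes}(i) and (iii) give, for all $\tau$ up to the exit from $B_R$,
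\begin{equation}\label{all}
\abs{E_x\mathcal A_\tau[u]}\leq M^C\Delta(\abs u+\omega)+C\mathcal J.
\end{equation}

Take $R=M^2\Lambda$, and put $\mathsf f=M^4\tilde N(\sup\abs f+M^2\Lambda\Lip f)$. Then $\abs u\leq\osc u+\mathsf f$ and $\omega\leq\Lambda^{-1/3}\abs u+CW\Lambda^{-2}\mathsf f$. So the right side of (\ref{all}) is at most
$$\Delta\big(M^C+CW\Lambda^{-1/3}\big)\osc u+\Delta\big(M^C+M^CW\Lambda^{-1/3}+CW^2\Lambda^{-2}\big)\mathsf f.$$
Passing from $\tc_n$ to $\tc_{n+1}$ adds at most $\abs\beta M^{-4}h_{n+1}\mathsf f$. As in Theorem \ref{induction}, $h_{n+1}$ and $\tilde h_{n+1}$ are at most $CM^4(1+\Lambda^{-2}W)$. Therefore
$$W_{n+1}(0)\leq1/\ep+\Lambda^{-1/4}\overline W_n\quad\text{on }\mathcal S_n.$$
On any event, we can instead apply (\ref{Wdef}) to each piece of the path. This gives $W_{n+1}(0)\leq\Lambda\mathcal N_n\overline W_n$.

Both bounds hold for all modifications, and at all earlier levels. Proposition \ref{cascade} now gives $\norm{W_j}_{20A}\leq2/\ep$ for $j\leq n+1$.

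\emph{Matching at the next level.} Outside an event of probability $\frac12\Lambda^{-A}$, we may assume that $\mathcal S_n$ holds, that $W\leq\Lambda^{1/10}$, and that the unit ball of level $n+1$ has no bad point. Let $x$ be in this ball, and repeat the argument around $x$ with $R=10r\Lambda$. Now $\abs u$ is the norm $[u]$ of level $n+1$. We have $\omega\leq C\Lambda^{-1/3}\abs u$ and $\mathcal J\leq\Lambda^{-1/5}\Delta\abs u$.

A step of level $n+1$ ends at the first mark, except with probability $\Lambda^{-1}$. On the exceptional event, the remaining error is bounded by (\ref{all}). The first part of Proposition \ref{holes}(iii), with (\ref{psi}), shows that the mean error of this step, computed with $\tc_n$, is
$$Z_K\varphi_1(x)+O(\Lambda^{-1/6}\Delta\abs u)=(a_{n+1}\dot\Q+\beta\Theta)\varphi'(x)+O(M^Ce_*\Delta\abs u).$$
Here we used (\ref{out}), the starred bounds for $\dot\Q$ and $\Theta$, and $\abs{\varphi'-\varphi_1}\leq C\omega$.

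In the new units $f=u-\varphi'$. By (\ref{reg}), $f=(\Q-1)\varphi'+O(M^Ce_*\abs u)$. So the integral of $f$ over the new step has mean $\Theta\varphi'(x)+O(M^Ce_*\abs u)$. Passing to $\tc_{n+1}$ subtracts $\beta$ times this mean, and so cancels the term in $\Theta$. Since $M^Ce_*=o(\ep^{6/5})$, the point $x$ is matched. This completes the induction.

\emph{The clocks.} With positive probability, $B_{3r}$ contains no defect, $\tilde h_n(0)\leq CM^4$, and the overwhelming bounds for $\Q$ and $\dot\Q$ hold. Let $u$ solve $\tilde{\mathcal L}u=1$ in $B_{20r}$, with zero boundary values. Then $[u]\leq M^C$, and
$$Z(0)[u]=(P-\tilde P)u(0)+(1-\varrho_n)+O(\Lambda^{-1}(1+\abs{\varrho_n})).$$
The first term is $O(M^Ce_*)$, as at level zero. The left side is $O(M^C\Delta_n)$, by (\ref{match}). So $\abs{\varrho_n-1}\leq\frac12$ for $n\geq n_1(\ep)$. Finally $\tc_n/\tc_{n+1}=1-\beta/\varrho_{n+1}$ with $\abs\beta\leq M\Delta_n$, and the remaining claims follow.
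\end{proof}

\section{The Scaling Limit and the Proofs of Theorems \ref{main} and \ref{exit}}\label{end}

From now on $\ep$ is fixed, and constants may depend on it. For $\ell>0$ let $X^\ell_t=\ell X_{t/\ell^2}$, where $X$ is the diffusion in the field $\xi^\ell$. This is the environment with microscopic length $\ell$, and all of these are built from the same $\xi$. The levels of $X^\ell$ have lengths $\ell\Lambda^n$.

For $L\geq\ell$, let $T^\ell(L)$ be the annealed mean exit time of $X^\ell$ from $B_L$, started at the origin. By Theorem \ref{induction}, $T^\ell(L)\asymp T_n$ when $L_n\leq L\leq L_{n+1}$, for any choice of $M$. The lower bound uses only that the origin is good with probability at least one half. To view the process \emph{at scale $L$} is to measure length in units of $L$, and time in any unit comparable with $T^\ell(L)$.

\begin{prop}\label{apriori}
View $X^\ell$ at scale $L$, and fix $\vartheta>0$ and a compact set $\mathcal C$. Each of the following holds with probability at least $1-\vartheta$ once $\ell/L$ is small enough. The constants do not depend on $\ell$, $L$ or $(\Phi,\gamma)$.
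\begin{enumerate}
\item[(i)] The mean exit time from $\mathcal C$ is bounded by a constant. For some $s>0$, the mean exit times from all the balls $B_s(x)$, $x\in\mathcal C$, are at most $\vartheta$.
\item[(ii)] The bound $\sup_{x\in\mathcal C}P_x(\tau_{B_s(x)}\leq t)\leq\vartheta$ holds for any given $s$ if $t$ is small, and for any given $t$ if $s$ is large.
\item[(iii)] Let $U$ satisfy a uniform exterior ball condition. For some $s>0$, and from every point within $s$ of $\partial U$, the path reaches distance $s$ from $\overline U$ before moving $\vartheta$, with probability at least $1-\vartheta$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (i) follows from the moment bound on $h_n$ and a union bound, since $T_{n+1}/T_n\geq\Lambda^{3/2}$.

For (ii), fix a center $y$ and $j$ consecutive levels $i$. Call $i$ successful if $\partial B_{\rho_i}(y)$ consists of good points of level $i$. By Control \ref{control} and Theorem \ref{BL}, fewer than half of the levels are successful with probability at most $2^j\Lambda^{-(A-1)j/4}$. On reaching a successful sphere, the path stays within $rL_i$ for a time $T_i$ with probability at least one half. So crossing all the spheres takes longer than the least of the $T_i$, except with probability $2^{-j/2}$.

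For given $t$, use $y=0$ and sufficiently high levels. For given $s$, use $j$ levels below $s$, and a grid of centers whose mesh is the length of the lowest level. There are $O_s(\Lambda^{dj})$ centers, so the union bound succeeds for large $j$.

For (iii), take a small $s_*$ and the scales $s_i=2^{-10i}s_*$, $1\leq i\leq j$, chosen to be scales of nodes. Use a grid of mesh $s_j/(100d)$ near $\partial U$. By Proposition \ref{nodes}, except with probability $Cs_j^{-d}2^j\pi^{cj/2}$, at least half of the nodes $v(y,s_i)$ are open for every $y$ in the grid. This bound tends to zero with $j$.

Start within $s=s_j/10$ of a boundary point, and let $\nu$ point from it to the center of its exterior ball. Try the open nodes at the nearest grid point in increasing order of scale. Each try reaches the exterior ball, at depth more than $s$, with probability at least $c_1$. The path stays within $21s_*$ of the boundary point, and all tries fail with probability at most $(1-c_1)^{j/2}$.
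\end{proof}

\begin{prop}\label{laws}
Let $X^\ell$ and $\tilde X^{\tilde\ell}$ come from environments satisfying (\ref{steady}). Suppose that the ratio of the larger of $\ell,\tilde\ell$ to the smaller is either one or at least $\Lambda_0$. Then there is a unique $\tc>0$ with the following property. Viewed at scale $L$, the quenched laws of $X^\ell_{t/\tc}$ and $\tilde X^{\tilde\ell}_t$ are at distance tending to zero in probability as $L/\max(\ell,\tilde\ell)\to\infty$, locally uniformly in the starting point. The convergence is uniform in $\ell$, $\tilde\ell$ and the environments. Moreover $\tc\,T^\ell(L)\asymp\tilde T^{\tilde\ell}(L)$ for $L\geq\max(\ell,\tilde\ell)$.
\end{prop}

\begin{proof}
Choose $M$ so that $\ell/\tilde\ell$ is an integer power of $\Lambda$, and apply Theorem \ref{contract}. It gives $\tc$ and the comparison of the time scales. Change the first clock by $\tc$, and work at scale $L$. By (\ref{Wdef}) and the bound on $W_n$, the following holds for the ball of radius $\rho_n$ of any level at a fixed distance from the scale $L$. With probability tending to one,
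\begin{equation}\label{approx}
\Big\lvert E_x\Big[u(X_\tau)-u(x)-\int_0^\tau f(X_s)\,ds\Big]\Big\rvert\leq o(1)\,(\osc u+\sup\abs f+\Lip f)
\end{equation}
for all test functions on the doubled ball and all stopping times up to the exit.

First we obtain equicontinuity. Compare $\tilde X^{\tilde\ell}$ with a third process $\tilde X^{\ell'}$, where $\ell'/\tilde\ell$ is a power of $\Lambda$ and $\ell'/L$ is of a fixed small order. By (\ref{approx}) with $f=0$, bounded $\tilde{\mathcal L}$-harmonic functions are close to harmonic functions of the third process. Those have a deterministic interior modulus of continuity, because its drift is bounded. By Proposition \ref{apriori}(i), a solution with bounded source is close to a harmonic function on every small ball. So bounded solutions with bounded sources are asymptotically equicontinuous, in probability.

Suppose the conclusion fails along a sequence. Use summable values of $\vartheta$ in the preceding estimates. We can then select a deterministic sequence of pairs of drifts which violates the conclusion, and along which (\ref{approx}), the equicontinuity, and Proposition \ref{apriori}(i) and (ii) all hold. By Proposition \ref{apriori}(ii) and Aldous' criterion \cite{A}, both sequences of laws are tight.

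Let $\mu>0$, let $g$ range over a bounded, asymptotically equicontinuous sequence, and put $u=(\mu-\tilde{\mathcal L})^{-1}g$. Then $u$ and $\tilde{\mathcal L}u=\mu u-g$ are asymptotically equicontinuous. On a large ball, approximate $\tilde{\mathcal L}u$ uniformly by functions with a fixed Lipschitz constant, and solve with the same boundary values. By Proposition \ref{apriori}(i), this changes $u$ by an arbitrarily small amount.

Apply (\ref{approx}), with $\tau$ the minimum of the exit time and an independent exponential time of rate $\mu$. By Proposition \ref{apriori}(ii), the exit is unlikely to come first. It follows that $(\mu-\mathcal L)^{-1}g-u\to0$ locally uniformly. Iterating, the Laplace transforms in time of the finite-dimensional distributions of the two processes have the same limits. So the two sequences of laws have the same limit points, which is a contradiction.

If two different constants had the stated property, the laws at large scales would be asymptotically invariant under a nontrivial change of clock, and hence under its powers. Proposition \ref{apriori}(i) and (ii) rule this out.
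\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix one environment. For $s\geq\Lambda_0$, let $\tc(s)$ be the constant of Proposition \ref{laws} for the pair $X^\ell$, $X^{s\ell}$. By scaling it does not depend on $\ell$. By uniqueness, $\tc(ss')=\tc(s)\tc(s')$. The comparison of time scales gives $\tc(s)\asymp s^2/T^1(s)$, which is locally bounded above and below. Hence $\tc(s)=s^{2-z}$ for some $z$, and $T^1(R)\asymp R^z$. By (\ref{settle}), $z=2-(1-\kappa)\ep+O(\ep^{3/2})$.

The processes $X^\ell_{\ell^{2-z}t}$ therefore have time scale of order one at length one. Any two of them are compared, with constant one, whenever the ratio of their microscopic lengths is at least $\Lambda_0$. Comparing two of them with a third, much finer one shows that their quenched laws are Cauchy in probability as $\ell\to0$, locally uniformly in the starting point. Let $\mathbf P^\xi_x$ be the limit.

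Along a subsequence the convergence is almost sure. So the limit is continuous in $x$ and inherits the Markov property. Together these give the strong Markov property. Covariance is inherited as well. Rescaling by $R$ in space and $R^z$ in time replaces $\ell$ by $\ell/R$ and $\xi$ by $\xi^R$, which gives the self-similarity.

Since $\xi^R$ has the law of $\xi$, taking $\ell=1/R$ gives (ii) for the fixed environment with $\tc=1$. For any other environment, apply Proposition \ref{laws} with $\tilde\ell=\ell$. The constant it gives does not depend on $\ell$, and (ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exit}]
Fix $\vartheta>0$, and take $s\leq\vartheta$ as in Proposition \ref{apriori}(iii). Let $\tau_-$ be the first time the rescaled path is within $s$ of $\partial U$. Let $\tau_+$ be the first time it is at distance $s$ from $\overline U$. With high probability, uniformly over starting points in $\overline U$, the time $\tau_+$ is bounded and the path moves at most $\vartheta$ during $[\tau_-,\tau_+]$.

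By Theorem \ref{main}, we can couple this path with a path of the limit so that, with high probability, they stay within $s/2$ of each other until time $\tau_+$. Both then leave $U$ during $[\tau_-,\tau_+]$, at points at most $3\vartheta$ apart. Since $g$ is uniformly continuous and $\vartheta$ is arbitrary, the convergence follows.

Suppose that the exit law of $\mathbf P^\xi_0$ from $B_1$ is deterministic. By isotropy it is uniform. By stationarity and self-similarity, the same is true almost surely for the exit law from the center of any given ball. By Fubini's theorem, the successive exit points from balls of radius $s$, each centered at the current position, form a martingale. Let $\sigma$ be the minimum of the exit time from $B_r$ and an independent exponential time of any given mean. Optional stopping gives $\abs{\mathbf E_0^\xi X_\sigma}\leq2s$ for all rational $s>0$. Hence $\mathbf E_0^\xi X_\sigma=0$ almost surely.

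On the other hand, take $R=\Lambda^n$ along a subsequence on which $T_n/R^z$ converges. By the coupling above, the mean displacement of a step of level $n$ converges in law to $\mathbf E_0^\xi X_\sigma$, for a suitable mean of the exponential time. At a good point, (\ref{good}) shows that this displacement is $\lambda_nH\xi_{1/\Lambda}(0)+O_\prec(\ep)$. The vector $H\xi_{1/\Lambda}(0)$ is Gaussian, with variance bounded below uniformly in $\ep$. By (\ref{settle}), the displacement therefore exceeds a fixed multiple of $\sqrt\ep$ with probability at least one half, for all large $n$. This is a contradiction.
\end{proof}

\end{document}
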